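\documentclass[letterpaper,12pt]{llncs}

\usepackage{geometry}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\tO}{\tilde{O}}
\newcommand{\Fp}{\mathbb{F}_p}
\def\etal{{\em et al.}}

\begin{document}

\title{Computing Modes and Frequency Moments\\ Faster than Sorting in Small Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\maketitle

\begin{abstract}
\normalsize
Given a read-only sequence $S[1..n]$ and $s$ words of working space, the frequencies of its symbols can be obtained by sorting, in $\tO(n^2/s)$ time. To our knowledge, no polynomially faster algorithm was known for the mode, the number of distinct symbols or the second frequency moment, even with randomization. Nor was one known for deciding element distinctness deterministically.

In this article we give a deterministic algorithm that computes the multiset of all the frequencies in time
$$\tO\left(\frac{n^2}{s\cdot\min(s,n/s)^{c}}\right),\qquad c=\frac{1}{1300}.$$
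This is polynomially faster than sorting whenever $n^{\epsilon}\le s\le n^{1-\epsilon}$. Within the same bounds we find a mode, compute frequency moments exactly, decide element distinctness, and count the $\alpha$-majorities and $\alpha$-minorities for any $\alpha$. The algorithm is oblivious: the positions it reads do not depend on the contents of $S$. Consequently, every Boolean function that is invariant under permuting the positions and renaming the symbols has an oblivious branching program with time-space product $n^{2-\Omega(1)}$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The {\em frequency} $f_c$ of a symbol $c$ in a sequence $S[1..n]$ is its number of occurrences. A {\em mode} is a symbol of largest frequency, an {\em $\alpha$-majority} is a symbol with $f_c>\alpha n$, and an {\em $\alpha$-minority} is one with $0<f_c\le\alpha n$. Two scans and $O(1/\alpha)$ words suffice to find the $\alpha$-majorities~\cite{MG82}, whereas a constant number of scans cannot determine the frequency of the mode in much less than linear space~\cite{AMS99,BJR07}. Gagie, He and Navarro~\cite{GHN20} start from this contrast, and design compressed dynamic data structures for $\alpha$-majorities as a tractable substitute for the mode. We return to the question behind it: how fast can the mode itself be computed when there is little room to work?

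In the {\em read-only} setting, an algorithm has random access to $S$, cannot modify it, and has $s$ words of working space. It can produce the symbols in sorted order in $\tO(n^2/s)$ time~\cite{Fre87,PR98}, where $\tO$ hides polylogarithmic factors. This yields the mode, and also the {\em frequency moments} $F_k=\sum_{c:f_c>0}f_c^k$, of which $F_0$ is the number of distinct symbols.

Several lower bounds suggest that sorting is the best one can do. An algorithm confined to complete scans needs $\tilde\Omega(n/s)$ of them~\cite{AMS99}. A comparison-based algorithm needs a time-space product of $n^{2-o(1)}$ just to decide {\em element distinctness}, that is, whether $F_0=n$~\cite{BFMUW87,Yao94}. Unrestricted algorithms need a product of $\tilde\Omega(n^2)$ to sort~\cite{BC82}, to list the symbols that occur once~\cite{Bea91}, or to compute $F_k$, $k\ne1$, on all the sliding windows of a sequence~\cite{BCM13}. For a single output, however, the general lower bounds are only slightly superlinear~\cite{Ajt02,BSSV03}, even for oblivious algorithms~\cite{BNS92}.

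One exception to the quadratic tradeoff is known. Beame, Clifford and Machmouchi~\cite{BCM13} decide element distinctness in $\tO(n^{3/2}/\sqrt s)$ randomized time by following walks in the graph of a random function. Chen~\etal~\cite{CJWW22} and Lyu and Zhu~\cite{LZ23} replaced that function by a pseudorandom one. The walks find pairs of equal symbols, and they slow down when there are many irrelevant pairs~\cite{BGNV18}. They are not known to help in the worst case with the mode, $F_0$ or $F_2$. Whether they can be derandomized is open (see Yu and Zhan~\cite{YZ24}), and we know of no deterministic algorithm for element distinctness that is polynomially faster than sorting. Recent work gets around bounds of this kind with a large additional {\em catalytic} memory, whose initial contents must be restored~\cite{BCCPV26,KKK26,MSW26}. No such memory is available here.

\paragraph{Our results.}
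We show that the frequencies can be computed polynomially faster than the symbols can be sorted. Let
$$\mathcal{T}(n,s)=\frac{n^2}{s\cdot\min(s,n/s)^{1/1300}}.$$
For every $1\le s\le n$, we compute the multiset of the nonzero frequencies deterministically, in $\tO(\mathcal{T}(n,s))$ time and $O(s)$ words (Theorem~\ref{thm:freq}). The time is thus $\tO(n^2/s^{1+c})$ for $s\le\sqrt n$, and $\tO(n\,(n/s)^{1-c})$ for $s\ge\sqrt n$, where $c=1/1300$.

The same bounds follow for finding a mode or a least frequent symbol, for the frequency moments, and for counting the $\alpha$-majorities and $\alpha$-minorities (Theorem~\ref{thm:apps}). As far as we know, these are the first polynomial improvements over $n^2/s$ for the mode, $F_0$ and $F_2$, with or without randomization, and the first deterministic one for element distinctness. The algorithm only makes left-to-right scans, some of which skip blocks of $S$ chosen in advance. Hence a quadratic time-space lower bound is false, even for oblivious branching programs, for every Boolean function of the multiset of frequencies (Corollary~\ref{cor:bp}).

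The exponent $c$ is small, and we have not optimized it. We gain nothing polynomial when $s$ is polylogarithmic, and for element distinctness alone the randomized algorithm remains faster.

Our approach is to arrange $S$ in tables whose rows are blocks of positions and whose columns are sets of symbols. A frequency moment is then a sum of low-degree polynomials, one per column. The input arrives by rows, and assembling the columns would amount to sorting. Instead, we compute several linear transformations of each table, called {\em views}. Any column of a view is determined by a small sketch, shared with other columns, together with a small fraction of the rows. The views lie on a low-degree curve through the true table, so interpolation recovers the values of the polynomials although the true columns are never assembled.

The ingredients have a history. We begin with the identity $y[J,T]=(y[J,T]+y[T,J])-y[T,J]$, which is the simplest case of coded caching~\cite{MN14}. Splittings into a part of low rank and a sparse part go back to Valiant~\cite{Val77}, and Pudl\'ak, R\"odl and Sgall~\cite{PRS97} found unexpected ones for permutations. Expanding a tensor power and classifying its terms by weight is a standard way to prove that a matrix is not rigid~\cite{AW17,Alm21}, and a related expansion underlies the recent algorithms for thin matrix products~\cite{AV26}. We put additive pieces on a curve by the share conversion of Cramer, Damg{\aa}rd and Ishai~\cite{CDI05}. Evaluating a polynomial through points of a curve is due to Beaver and Feigenbaum~\cite{BF90}, and Cook and Mertz~\cite{CM24} used it to save space. What we add is a family of views in which the sketch and the restriction to few rows can be exploited at the same time, for polynomials of large degree, and a deterministic reduction from frequencies to those views.

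\section{Preliminaries}
\label{sec:pre}

The symbols are integers in $[0..2^b-1]$, where $b\ge\lg n$. We work on a RAM with words of $\Theta(b)$ bits, and $\tO$ hides factors $b^{O(1)}$. For alphabets of polynomial size these factors are polylogarithmic in $n$. The output goes to a write-only stream. A {\em scan} reads $S$ from left to right. An algorithm is {\em oblivious} if the sequence of positions it reads depends only on $n$, $b$ and $s$.

We use three standard tools, whose short proofs we include. For a set $U$ of symbols, let $S_U$ be the sorted list of the entries of $S$ that belong to $U$.

\begin{lemma}\label{lem:select}
Suppose membership in $U$ can be tested in $\tO(1)$ time. Given $t\le n$ positions of $S_U$, the symbols at those positions and their frequencies can be found with $b+1$ scans, in $\tO(n)$ time and $O(t)$ words.
\end{lemma}

\begin{proof}
The symbol $S_U[r]$ is the largest $x$ such that fewer than $r$ entries of $S_U$ are smaller than $x$. We determine its bits from the most significant one down, for all $t$ positions in parallel. Each bit requires counting the entries below $t$ thresholds. This takes one scan: we sort the thresholds, locate each entry among them by binary search, and take prefix sums of the counts. A last scan gives the frequencies. \qed
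\end{proof}

\begin{lemma}\label{lem:heavy}
For any integer $\theta\ge1$, the symbols with frequency at least $\theta$ can be reported obliviously, each once and with its frequency, in $\tO(n+n^2/(\theta s))$ time and $O(s)$ words.
\end{lemma}

\begin{proof}
In sorted order, each such symbol occupies a position that is a multiple of $\theta$. We apply Lemma~\ref{lem:select} to those positions from left to right, $s$ at a time, and discard the repeated and the infrequent symbols. \qed
\end{proof}

The last tool is the greedy rule for balancing vectors (see, e.g., Alon and Spencer~\cite{AS16}).

\begin{lemma}\label{lem:halve}
Let $x_1,\ldots,x_t$ be vectors of $K$ nonnegative integers, where $t$ is even and the coordinates of each vector add up to at most $\tau$. With $O(tK)$ arithmetic operations we can divide them into two sets of $t/2$ vectors so that, in every coordinate, the sum of either set exceeds $\frac12\sum_i x_i$ by at most $\frac12\tau\sqrt t$.
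\end{lemma}

\begin{proof}
Let $d_i=x_{2i-1}-x_{2i}$. Since the vectors are nonnegative, $\|d_i\|_2^2\le2\tau^2$. Starting from $\Delta=0$, we add to $\Delta$ whichever of $d_i$ and $-d_i$ has a nonpositive inner product with it. At the end, $\|\Delta\|_2^2\le t\tau^2$. The sign chosen tells which of $x_{2i-1}$ and $x_{2i}$ goes to the first set, and the two sums are $\frac12(\sum_i x_i\pm\Delta)$. \qed
\end{proof}

\section{Evaluating Polynomials on the Columns of a Table}
\label{sec:views}

This section contains the algebraic part of the solution. Fix an odd prime $p$ and an integer $h\ge1$, and let
$$g=2^{h/16},\qquad Q=32^h,\qquad K=Q^2 .$$
A {\em table} is a $K\times K$ matrix $y$ over $\Fp$. Its rows $J$ and its columns $T$ are indexed by the strings of $2h$ digits from $[0..31]$. We write $y_T$ for column $T$, and $y_C$ for the restriction of $y$ to a set $C$ of columns.

\begin{definition}\label{def:view}
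A linear map $M$ from tables to tables is a {\em view} if the columns can be partitioned into $Q$ {\em classes} of $Q$ columns each, and each class $C$ can be assigned a set of rows $R(C)$, so that:
\begin{enumerate}
\item every row belongs to at most $Q/g$ of the sets $R(C)$; and
\item for every class $C$, the map $y\mapsto(My)_C$ has rank at most $KQ/g$ on the tables that are zero on the rows in $R(C)$.
\end{enumerate}
\end{definition}

Thus the $KQ$ entries of $(My)_C$ are determined by the rows in $R(C)$ and a linear sketch that is $g$ times smaller than $(My)_C$. The identity map is far from being a view. We will show that, for the purpose of evaluating polynomials, a few views can replace it.

\subsection{Splitting the Identity}

For $1\le r\le 2h$, let $X_r$ be the linear map defined by $(X_ry)[J,T]=y[J',T']$, where $J'$ and $T'$ are obtained from $J$ and $T$ by exchanging their $r$-th digits. These maps commute, and $X_r^2$ is the identity $I$. For $A\subseteq[1..2h]$, let
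$$Z_A=\prod_{r\in A}(-X_r)\prod_{r\notin A}(I+X_r).$$
Expanding the product of the $2h$ identities $I=(I+X_r)-X_r$ gives
\begin{equation}\label{eq:split}
\sum_{A\subseteq[1..2h]}Z_A=I .
\end{equation}
A factor $X_r$ forces one digit of the rows that are read, and a factor $I+X_r$ roughly halves the rank. We will use the first effect on half of the digits and the second on the other half.

A {\em selection} is a set $P\subseteq[1..2h]$ that contains exactly one of $2i-1$ and $2i$ for each $1\le i\le h$. We say that $A$ is {\em bad} for $P$ if
$$|A\cap P|<h/10\qquad\mbox{and}\qquad|A\setminus P|>h/3 .$$
The next two proofs use the fact that each of the numbers
\begin{equation}\label{eq:numbers}
\tfrac{35}{32}\cdot4^{-1/10},\qquad \tfrac{97}{128}\cdot2^{1/3},\qquad \left(\tfrac23\right)^{1/3}\cdot2^{1/10}
\end{equation}
is less than $0.957<2^{-1/16}$. Hence its $h$-th power is less than $1/g$.

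\begin{lemma}\label{lem:view}
Let $P$ be a selection, and let $M$ be a linear combination of maps $Z_A$ such that $A$ is not bad for $P$. Then $M$ is a view.
\end{lemma}

\begin{proof}
We put two columns in the same class if they agree on all the digits in $P$. This gives $Q$ classes of $Q$ columns. We let $R(C)$ be the set of rows that agree with the columns of $C$ on at least $h/10$ of the digits in $P$.

For a fixed row and a uniformly random class, the number $Y$ of agreements is binomial with parameters $h$ and $1/32$. By Markov's inequality applied to $4^Y$,
$$\Pr[Y\ge h/10]\le(35/32)^h\,4^{-h/10}<1/g .$$
This proves the first condition.

For the second, fix a class $C$ and a table $y$ that is zero on the rows in $R(C)$. Consider a set $A$ that is not bad for $P$. Suppose first that $|A\cap P|\ge h/10$. The map $Z_A$ is a signed sum of products of distinct exchanges, and every product includes $X_r$ for all $r\in A$. Therefore, for $T\in C$, the entry $(Z_Ay)[J,T]$ is a signed sum of entries $y[J',T']$ with $J'_r=T_r$ for all $r\in A\cap P$. These rows $J'$ belong to $R(C)$, so $(Z_Ay)_C=0$.

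Otherwise $|A\setminus P|\le h/3$. A cell in the columns of $C$ is specified by the digits $J_r$ for $r\in P$ and the pairs $(J_r,T_r)$ for $r\notin P$. The space of all restrictions to $C$ is therefore
$$\Fp^{\,Q}\otimes\bigotimes_{r\notin P}\Fp^{\,32\times32},$$
and for $r\notin P$ the map $X_r$ acts on it by transposing the $r$-th factor. As $p$ is odd, that factor has a basis of $528$ symmetric and $496$ antisymmetric matrices. We take the product basis, which has $KQ$ elements, and let $E$ be the span of those with at most $h/3$ antisymmetric factors.

If $r\notin A$ then $X_rZ_A=Z_A$. Hence $(Z_Ay)_C$ involves only basis elements whose antisymmetric factors lie in $A\setminus P$, and so it belongs to $E$. Since $E$ does not depend on $A$ or $y$, the rank to be bounded is at most $\dim E$.

In a uniformly random basis element, the number $Y'$ of antisymmetric factors is binomial with parameters $h$ and $496/1024=31/64$. Markov's inequality applied to $2^{-Y'}$ gives
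$$\frac{\dim E}{KQ}=\Pr[Y'\le h/3]\le(97/128)^h\,2^{h/3}<1/g .$$
\qed
\end{proof}

No selection is good for all the terms of (\ref{eq:split}). We next find a short list of selections such that each term is bad for very few of them.

\begin{lemma}\label{lem:selections}
For any $N\le g$ there are selections $P_1,\ldots,P_N$ such that every $A\subseteq[1..2h]$ is bad for at most $2h+1$ of them. They can be found in $K\cdot h^{O(1)}$ time and space.
\end{lemma}

\begin{proof}
Fix $A$ and choose $P$ uniformly at random. The variable
$$V=(3/2)^{|A\setminus P|}\,(1/2)^{|A\cap P|}$$
is a product of $h$ independent factors, one for each pair $\{2i-1,2i\}$. The expectation of a factor is $1$, $1$ or $3/4$, according to whether $A$ contains zero, one or two elements of the pair. Thus $\mathbb{E}[V]\le1$. If $A$ is bad for $P$ then $V>(3/2)^{h/3}\,2^{-h/10}$, which exceeds $g$ by (\ref{eq:numbers}). So $A$ is bad with probability less than $1/g$.

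We choose the selections one at a time. Let $t_A$ be the number of those chosen so far for which $A$ is bad, and let $\Phi=\sum_A2^{t_A}$. Initially $\Phi=2^{2h}$. A random selection multiplies $\Phi$ by at most $1+1/g$ in expectation, and we take the one that minimizes the new value. After $N\le g$ steps we have $\Phi\le e\cdot2^{2h}<2^{2h+2}$, so $t_A\le2h+1$ for all $A$. We examine $N\cdot2^h\cdot4^h\le K$ pairs $(P,A)$ in total. \qed
\end{proof}

\subsection{Interpolating from Views}

We now allow the entries of a table to be vectors in $\Fp^{\,w}$, for any $w$. A linear map on tables is then applied to each of the $w$ coordinates separately, and a column consists of $Kw$ field elements. Combining Lemmas~\ref{lem:view} and~\ref{lem:selections} gives the main result of this section.

\begin{theorem}\label{thm:views}
Let $D\ge1$ be an integer and $N=(2h+1)D+1$, and suppose that $N\le g$ and $N<p$. There are views $M_1,\ldots,M_N$ and scalars $\lambda_1,\ldots,\lambda_N$ such that
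$$\varphi(y_T)=\sum_{v=1}^N\lambda_v\,\varphi\big((M_vy)_T\big)$$
for every table $y$ with entries in $\Fp^{\,w}$, every column $T$, and every polynomial $\varphi$ of degree at most $D$ in $Kw$ variables. Given $v$, we can compute $\lambda_v$, the matrix of $M_v$, its classes and the sets $R(C)$ with $O(K^4)$ operations and $O(K^4)$ space.
\end{theorem}

\begin{proof}
Take the selections of Lemma~\ref{lem:selections}, and define
$$\pi_A(x)=\prod_{v\,:\,A\ \mathrm{is\ bad\ for}\ P_v}\left(1-\frac xv\right),\qquad M(x)=\sum_A\pi_A(x)\,Z_A .$$
Each $\pi_A$ has degree at most $2h+1$ and satisfies $\pi_A(0)=1$. Thus $M(0)=I$, by (\ref{eq:split}). Let $M_v=M(v)$. The sets $A$ that are bad for $P_v$ have coefficient zero in $M_v$, so $M_v$ is a view by Lemma~\ref{lem:view}.

The univariate polynomial $x\mapsto\varphi((M(x)y)_T)$ has degree at most $(2h+1)D=N-1$, and its value at $0$ is $\varphi(y_T)$. Lagrange interpolation from the points $1,\ldots,N$ gives the formula, with $\lambda_v=\prod_{u\ne v}u/(u-v)$.

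Finally, the matrix of $M_v$ has $K^4$ entries. It is a combination of $4^h$ maps $Z_A$, each a signed sum of at most $4^h$ permutations of the $K^2$ cells. Since $16^h\le K$, it can be written down within the stated bounds. The classes and the sets $R(C)$ are given explicitly by $P_v$. \qed
\end{proof}

\section{Computing the Frequencies}
\label{sec:freq}

Let $\gamma$ be the largest power of two such that $\gamma^{1300}\le\min(s,n/s)$. Our goal is time $\tO(n^2/(s\gamma))$, which is $\tO(\mathcal{T}(n,s))$. For now we allow ourselves $O(sb)$ words. We apply Section~\ref{sec:views} with $h=32\lg\gamma$ and $D=(2b+2)\gamma$, so that
$$g=\gamma^2,\qquad Q=\gamma^{160},\qquad K=\gamma^{320},\qquad N=(2h+1)D+1=\tO(\gamma).$$
If $N>g$ then $\gamma=\tO(1)$, and Lemma~\ref{lem:heavy} with $\theta=1$ already meets the goal. We therefore assume that $N\le g$, which also implies $b<\gamma$.

We let $p$ be a prime with $n<p\le2n$. It can be found by sieving that interval in segments of length $s$, in $\tO(n+n^{3/2}/s)$ time. We also set
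$$\tau=KQg=\gamma^{482},\qquad\kappa=4K\tau,\qquad B=2^{\lfloor\lg(s/K)\rfloor},\qquad\Gamma=B/K^3 .$$
As $s\ge\gamma^{1300}$ and $n\ge s\gamma^{1300}$, the integer $\Gamma$ is a multiple of $g$, and
\begin{equation}\label{eq:params}
K^4\le s,\qquad K^6\le n,\qquad \frac{sQg}{2}<B\tau\le sQg\le\frac{n}{KQ\tau}.
\end{equation}
The last inequality says that $s\gamma^{1124}\le n$.

We divide $S$ into $K$ consecutive {\em blocks} of length at most $\lceil n/K\rceil$, which will be the rows of the tables. The {\em load vector} of a set of symbols gives, for each block, the number of occurrences of those symbols in the block. The {\em load} of the set is the largest of these $K$ numbers.

\subsection{Arranging the Symbols in Tables}

The columns will be sets of symbols, called {\em lanes}, and all the cells of a table must have the same size. We therefore need each lane to be spread evenly over the blocks. A few symbols, the {\em splitters}, are set aside in the process and counted directly.

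\begin{lemma}\label{lem:arrange}
The symbols occurring in $S$ can be partitioned into splitters and $O(n/(sQg))$ sets called {\em rounds}. Each round has at most $B\tau$ occurrences and is partitioned into $\Gamma K$ lanes of load at most $\kappa$. We can visit the rounds one by one, and report each splitter once with its frequency, obliviously, in $\tO(n^2/(sQg))$ total time and $O(s)$ words. While visiting a round, we can test whether a symbol of $S$ belongs to it, and find its lane, in $\tO(1)$ time.
\end{lemma}

\begin{proof}
We first describe how to {\em cut} a set $U$ of symbols into $t$ {\em buckets}. Let $m=|S_U|$. Using Lemma~\ref{lem:select}, we find the symbols $c_j=S_U[\lceil jm/t\rceil]$ for $1\le j\le t$, and report the distinct ones as splitters. With $c_0=-1$, the $j$-th bucket consists of the symbols of $U$ strictly between $c_{j-1}$ and $c_j$. It has at most $m/t$ occurrences, and every symbol of $U$ that occurs in $S$ is a splitter or lies in a bucket. One more scan computes the load vectors of the buckets. If $m=0$, the buckets are empty and we make the same scans anyway.

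To form the rounds we traverse a complete binary tree in depth-first order. The root holds the whole alphabet, and each node at depth $d$ holds a set of load at most
$$L_d=\left\lceil\frac nK\right\rceil\left(\frac{1+1/b}{2}\right)^{d}.$$
At an internal node we cut the set into $t=K^2b^2$ buckets, each with at most $KL_d/t$ occurrences. We distribute the buckets between the two children using Lemma~\ref{lem:halve}. The load of a child is then at most $\frac12L_d+\frac12KL_d/\sqrt t=L_{d+1}$, as required.

The leaves are at the smallest depth $d^*$ with $L_{d^*}\le B\tau/K$. For $d\le b$ we have $L_d\le e\lceil n/K\rceil/2^d$. Since $2^b\ge n$, it follows that $d^*\le b$. By the minimality of $d^*$ and (\ref{eq:params}), the tree has $O(n/(B\tau))=O(n/(sQg))$ nodes.

The set at a leaf has at most $B\tau$ occurrences. We cut it into $B$ buckets, each with at most $\tau$ occurrences, and their union is a round. We then halve this collection of buckets repeatedly with Lemma~\ref{lem:halve}, until every part has $K^2$ buckets. The $B/K^2=\Gamma K$ parts are the lanes. Halving a part with $2^jK^2$ buckets adds an excess of at most $\frac12\tau K2^{j/2}$, which is afterwards halved $j-1$ times. The load of a lane is therefore at most
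$$\frac{B\tau/K}{B/K^2}+\sum_{j\ge1}\tau K\,2^{-j/2}=(2+\sqrt2)K\tau<\kappa .$$

For each node on the current path we keep the symbols $c_j$ and the destination of each bucket. This takes $O(b^3K^2+B)=O(s)$ words, and lets us locate a symbol with $O(b)$ binary searches. The load vectors at the current node take $O(b^2K^3+BK)=O(s)$ words. Each node requires a fixed number of scans and $\tO(n)$ time. \qed
\end{proof}

We group the lanes of a round into $\Gamma$ tables of $K$ lanes each. The entry $y[J,T]$ of a table consists of $\kappa$ {\em slots} of $b+1$ field elements, so $w=\kappa(b+1)$. The $i$-th slot describes the $i$-th occurrence in block $J$ of a symbol of lane $T$. It holds a flag equal to $1$, followed by the $b$ bits of the symbol. If there is no such occurrence, the slot is zero. The tables are not stored, but we can generate their nonzero slots as we read a block, by keeping one counter per lane.

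\subsection{Computing the Moments of a Round}

Let $u$ and $u'$ range over the $K\kappa$ slots of a column. Denote by $a_u$ the flag of slot $u$, and by $z_{u,1},\ldots,z_{u,b}$ its other elements. For $1\le k\le\gamma$, define the polynomial
$$\varphi_k=\sum_u a_u\Bigg(\sum_{u'}a_ua_{u'}\prod_{j=1}^b\Big(1-(z_{u,j}-z_{u',j})^2\Big)\Bigg)^{k-1}.$$
Its degree is at most $1+(k-1)(2b+2)\le D$. Using this formula, all of $\varphi_1,\ldots,\varphi_\gamma$ can be evaluated at any point in $\tO((K\kappa)^2)$ time and $O(\gamma)$ additional words.

A column of one of our tables contains all the occurrences of the symbols in its lane. If slot $u$ holds symbol $c$, then the inner sum equals $f_c$. Consequently
\begin{equation}\label{eq:moment}
\varphi_k(y_T)\equiv\sum_{c\ \mathrm{in\ lane}\ T}f_c^{\,k}\pmod p .
\end{equation}

A round has about $Qg$ times more occurrences than fit in memory, so assembling its columns directly would take about $Qg$ scans. The next lemma uses the equivalent of only $2NQ$ scans.

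\begin{lemma}\label{lem:round}
The sums of $f_c^{\,k}$ over the symbols $c$ of the current round can be computed modulo $p$, for all $1\le k\le\gamma$, obliviously, in $\tO(NQn)$ time and $O(sb)$ words.
\end{lemma}

\begin{proof}
By (\ref{eq:moment}) and Theorem~\ref{thm:views}, it suffices to add up $\lambda_v\varphi_k((M_vy)_T)$ over all the views $v$, the tables $y$ of the round, and their columns $T$. We keep one accumulator for each $k$, and process the $NQ$ pairs formed by a view $M_v$ and one of its classes $C$, one after another.

For such a pair, Definition~\ref{def:view} and Gaussian elimination give matrices $G$, $H$ and $W$ with
$$(M_vy)_C=G\,(Hy)+Wy .$$
Here $Hy$ has at most $KQ/g$ entries, and $Wy$ depends only on the rows in $R(C)$. We then proceed in two steps.
\begin{enumerate}
\item We scan $S$ once and compute the sketch $Hy$ for all the $\Gamma$ tables.
\item We divide the tables into $g$ batches of $\Gamma/g$. For each batch, we read only the blocks in $R(C)$ and compute $Wy$ for the tables of the batch. Adding $G(Hy)$ gives $(M_vy)_C$. We evaluate the polynomials on its $Q$ columns, update the accumulators, and discard the batch.
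\end{enumerate}
Since $H$ and $W$ are linear, each slot is added to the appropriate results as soon as it is generated. The positions read depend only on the parameters.

The sketches occupy at most $\Gamma(KQ/g)w$ words, and a batch occupies $(\Gamma/g)KQw$ words. Both quantities are equal to
$$\frac{B}{K^3}\cdot\frac{KQ}{g}\cdot4K\tau(b+1)=\frac{4B\tau(b+1)}{Qg}=O(sb).$$
The matrices occupy $O(K^4)=O(s)$ words.

We now count the positions read for one view. Step 1 reads $Qn$ positions over all the classes. In step 2, each block is read for at most $Q/g$ classes, and $g$ times for each of them. So this step also reads at most $Qn$ positions. Each position is located in $\tO(1)$ time by Lemma~\ref{lem:arrange}.

It remains to check that the other work is $\tO(n)$ per pair.
\begin{itemize}
\item Computing the matrices takes $\tO(K^6)$ time.
\item There are at most $B\tau$ nonzero slots. Each is added to at most $KQ$ entries in step 1, and again in at most one batch of step 2. This takes $\tO(B\tau KQ)$ time.
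\item Initializing the entries and multiplying by $G$ take $\tO(\Gamma(KQ)^2w)=\tO(B\tau K)$ time.
\item Evaluating the polynomials takes $\tO(\Gamma Q(K\kappa)^2)=\tO(B\tau\cdot KQ\tau)$ time.
\item Resetting the $\Gamma K$ lane counters at the start of every block takes $O(gK\cdot\Gamma K)=O(B)$ time.
\end{itemize}
All of these are $\tO(n)$ by (\ref{eq:params}). The total time is thus $\tO(NQn)$. \qed
\end{proof}

\subsection{Recovering the Frequencies}

The first $\gamma$ moments determine the small frequencies once the large ones are known, and Lemma~\ref{lem:heavy} finds the large ones quickly. This yields our main result.

\begin{theorem}\label{thm:freq}
For any $1\le s\le n$, the multiset of the nonzero frequencies of a read-only sequence $S[1..n]$ can be written out by a deterministic oblivious algorithm that uses $O(s)$ words and
$$\tO\left(\frac{n^2}{s\cdot\min(s,n/s)^{1/1300}}\right)$$
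time.
\end{theorem}

\begin{proof}
We visit the rounds using Lemma~\ref{lem:arrange} and apply Lemma~\ref{lem:round} to each. We add the contributions of the splitters directly, in $\tO(n\gamma)$ total time. This gives $F_1,\ldots,F_\gamma$ modulo $p$, in time
$$\tO\left(\frac{n}{sQg}\cdot NQn+n\gamma\right)=\tO\left(\frac{n^2}{s\gamma}\right),$$
because $N=\tO(\gamma)$, $g=\gamma^2$ and $\gamma^2\le n/s$.

Next we apply Lemma~\ref{lem:heavy} with $\theta=\gamma+1$, within the same time bound. We output each frequency larger than $\gamma$ and subtract its powers from the moments. Let $m_j$ be the number of symbols with frequency exactly $j$. We are left with the values
$$\sum_{j=1}^{\gamma}m_j\,j^k\bmod p,\qquad k=1,\ldots,\gamma .$$
The matrix $(j^k)$ is invertible, since $1,\ldots,\gamma$ are distinct and nonzero modulo $p$. We solve the system in $\tO(\gamma^3)$ time. As $0\le m_j\le n<p$, this determines the integers $m_j$, and we output $m_j$ copies of each $j$.

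The algorithm uses $O(sb)$ words, and only $O(s)$ in the case $N>g$. We finally run it with $\lceil s/b\rceil$ in place of $s$. This changes the time by a factor $\tO(1)$ and reduces the space to $O(s)$ words. Note that if $s<b$ then $\gamma=1$, and we are in the case $N>g$. \qed
\end{proof}

\section{Finding Modes, $\alpha$-Majorities and $\alpha$-Minorities}
\label{sec:apps}

Theorem~\ref{thm:freq} gives the frequencies without saying which symbols have them. One symbol with a desired frequency can be recovered by binary search on the alphabet.

\begin{theorem}\label{thm:apps}
For any $1\le s\le n$, each of the following problems on read-only sequences of total length $n$ can be solved deterministically and obliviously, in $O(s)$ words and $\tO(\mathcal{T}(n,s))$ time:
\begin{enumerate}
\item computing $F_k$ for any constant integer $k\ge0$, and in particular deciding element distinctness;
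\item finding a mode and a least frequent occurring symbol, with their frequencies;
\item for any $0<\alpha<1$, counting the $\alpha$-majorities and the $\alpha$-minorities, and reporting one of each kind if it exists;
\item counting the distinct symbols common to two sequences, and deciding whether one sequence is a permutation of the other.
\end{enumerate}
\end{theorem}

\begin{proof}
The moments, the extreme frequencies and the counts in item 3 are computed with $O(1)$ additional words as the frequencies are written out.

Now suppose we want a symbol whose frequency lies in a given interval of positive integers. For a threshold $x$, consider the sequence with entries $\min(S[i],x)$, which we generate on the fly. Its frequencies are those of the symbols smaller than $x$, together with the number of entries that are at least $x$, if there are any. We obtain that number with one scan. Theorem~\ref{thm:freq} then tells us whether some symbol smaller than $x$ has its frequency in the interval. A binary search on $x$ finds such a symbol in $b$ runs, which we make even if there is none.

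For item 4, let the sequences be $S'$ and $S''$, with frequencies $f'_c$ and $f''_c$, and let $S$ be their concatenation. They have $F_0(S')+F_0(S'')-F_0(S)$ symbols in common. Moreover,
$$\sum_c(f'_c-f''_c)^2=2F_2(S')+2F_2(S'')-F_2(S),$$
which is zero exactly when one sequence is a permutation of the other. To run on $S'$ or $S''$ with length parameter $n$, we replace the entries of the other sequence by a new symbol and discount its known frequency. \qed
\end{proof}

Since there is no preprocessing, the theorem also applies to any range $S[i..j]$, with the length of the range in place of $n$. Item 3 cannot be extended to listing. For $\alpha=1/n$ the $\alpha$-minorities are the symbols that occur once, and listing them takes $\tilde\Omega(n^2/s)$ time~\cite{Bea91}. Counting them is therefore polynomially easier than listing them.

We conclude with a consequence for branching programs, where time is the number of positions read and space is the logarithm of the width.

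\begin{corollary}\label{cor:bp}
Consider a Boolean function on sequences of length $n$ over an alphabet of size $n^{O(1)}$ that is invariant under permutations of the positions and under permutations of the alphabet. It has a deterministic oblivious branching program with space $\tO(\sqrt n)$ and time $\tO(n^{3/2-1/2600})$.
\end{corollary}

\begin{proof}
Such a function depends only on the multiset of the frequencies. These add up to $n$, so they take fewer than $\sqrt{2n}$ distinct values. We run Theorem~\ref{thm:freq} with $s=\lceil\sqrt n\rceil$ and store each distinct value with its multiplicity. The states of the memory between consecutive reads form the layers of the program, and the final state determines the answer. \qed
\end{proof}

\section{Conclusions}
\label{sec:conclusions}

We have shown that the mode and the other exact frequency statistics of a read-only sequence can be computed polynomially faster than by sorting, for all polynomial space bounds away from linear. Neither randomness nor adaptive reading is needed. The algorithm escapes the known lower bounds because it skips blocks, does arithmetic on the symbols, and never associates most of the frequencies with their symbols. Theorem~\ref{thm:views} applies to arbitrary polynomials of low degree, so it may be useful for other problems that are usually solved by sorting and then aggregating.

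Two questions remain. The first is the best exponent, and in particular whether a deterministic algorithm, or any algorithm for the mode, can approach the $\tO(n^{3/2}/\sqrt s)$ time of randomized element distinctness. The second is whether the mode can be found in $O(n^{2-\epsilon})$ time with polylogarithmic space. Our sketches must be stored, so the gain we obtain is bounded by a power of the space, and that case seems to need a different idea.

\end{document}
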